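\documentclass[a4paper,10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[all,cmtip]{xy}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\def\Q{{\mathbb{Q}}}
\def\C{{\mathbb{C}}}
\def\P{{\mathbb{P}}}
\def\O{{\mathcal{O}}}
\def\eps{\varepsilon}
\def\eo{e_{\mathrm{orb}}}
\DeclareMathOperator{\ld}{ld}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Supp}{Supp}

\begin{document}

\title[A Bogomolov--Miyaoka--Yau inequality for stable surfaces]{A Bogomolov--Miyaoka--Yau inequality for stable surfaces with many singularities}
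\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a complex projective surface with ample canonical class and $\eps$-log canonical singularities satisfies $K^2\le 9\chi(\O)/\eps^2$, however many singular points it has. For $\eps=1$ this is the Bogomolov--Miyaoka--Yau inequality, and as $\eps\to0$ the constant $9$ cannot be lowered below $8$. On any normal stable surface whose points have multiplicity at most $m$, we bound $K^2$ and the length of each non-ADE singularity by explicit multiples of $m^2\chi$. As an application, these surfaces form a bounded family once $\chi$ and $m$ are fixed, with no assumption on the volume. In particular, the $\eps$-log canonical rational surfaces with ample canonical class are bounded.
\end{abstract}

\maketitle

\section{Introduction}\label{intro}

By a theorem of Alexeev \cite{A94}, the stable surfaces of Koll\'ar and Shepherd-Barron \cite{KSB88} with a given volume $K^2$ form a bounded family. For surfaces with ADE singularities one may fix $\chi=\chi(\O)$ instead, because of the Bogomolov--Miyaoka--Yau inequality $K^2\le 9\chi$. That inequality remains true for T-singularities, but it already fails for the singularity $\frac16(1,1)$. In fact rational surfaces with quotient singularities and ample canonical class have arbitrarily large volume. \textit{Is $K^2$ bounded in terms of $\chi$ and the local type of the singularities, when their number is arbitrary?}

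The orbifold form of the inequality \cite{M84,L03} does not answer this. It has one correction term for each singular point (Proposition~\ref{classical}), and when these terms are positive it does not limit their number. The known boundedness theorems for $\eps$-log canonical ($\eps$-lc) surfaces of general type assume a bound on $K^2$ \cite{A94} or on $4c_2-c_1^2$ \cite{Mo17}; see also \cite[\S9]{KM99}. For T-singularities, effective bounds on lengths in terms of $K^2$ were found by Rana and Urz\'ua \cite{RU19}, Evans and Smith \cite{ES20}, and Figueroa, Rana and Urz\'ua \cite{FRU23}. Those papers leave out rational surfaces, where one lacks control of the degree of the exceptional curves in a minimal model.

\textit{We answer the question affirmatively for all normal stable surfaces, including the rational ones.} Below, $W$ is a normal complex projective surface with log canonical singularities and $K_W$ ample, $\chi=\chi(\O_W)$, and $0<\eps\le1$.

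\begin{theorem}[Corollary~\ref{epsbound}]\label{A}
If $W$ is $\eps$-lc, then
$$K_W^2\le \frac{9\chi}{\eps^2}.$$
More precisely, $K_W^2\le 9\chi$ for $\eps>\frac13$, and $K_W^2\le 9\big(\frac1\eps-\frac32\big)^2\chi$ for $\eps\le\frac13$.
\end{theorem}

This is close to optimal. For each $\eps=2/m$ with $m\geq 6$ there is a rational $W$ with $K_W^2=8(\frac1\eps-\frac32)^2$. For $\eps=\frac27$ and $\eps=\frac2{15}$ there are rational surfaces with $K_W^2=35$ and $315$, where our bounds are $36$ and $324$ (Example~\ref{lines}).

The \textit{length} of a singularity is the number of exceptional curves in its minimal resolution. The second theorem covers all log canonical singularities. It confines the non-ADE ones to an explicit finite list of dual graphs which does not depend on $K^2$.

\begin{theorem}[Theorem~\ref{length}, Corollary~\ref{bounded}]\label{B}
Let $m\ge2$, and suppose that all points of $W$ have multiplicity at most $m$. Then $K_W^2\le\frac94(m+3)^2\chi$, and each non-ADE singularity of $W$ has length at most $125(m+4)^2\chi$. For fixed $m$ and $\chi$, these surfaces form a bounded family.
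\end{theorem}

In particular the $\eps$-lc surfaces with $K$ ample and $p_g=0$ are bounded. This is a counterpart of Alexeev's boundedness of $\eps$-lc surfaces with $-K$ ample \cite{A94}.

The proofs use a diagram
$$\xymatrix{ & X\ar[ld]_{\pi}\ar[rd]^{\phi} & \\ Y & & W}$$
in which $\phi$ is the minimal resolution and $\phi^*K_W=K_X+\Delta$. In \cite{RU19,FRU23} the left-hand surface is a minimal model of $X$. We use instead the minimal model of $K_X+\tau\Delta$, for a small $\tau$ that depends only on the local types. In Section~\ref{s3} the Hodge index theorem reduces the problem to counting, with weights, the components of $\Delta$ that survive on $Y$. The count comes from an inequality proved in Section~\ref{s4}, in which neither $c_2(X)$ nor the number of blow-ups appears. For disjoint smooth curves $C_i$ of genus $g_i$ and coefficients $0<\alpha_i\le\frac14$, it reads
$$\operatorname{vol}\Big(K_X+\sum\alpha_iC_i\Big)\le 9\chi(\O_X)+\sum\big(6\alpha_i(g_i-1)-3\alpha_i^2C_i^2\big),$$
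provided the divisor is big and no $C_i$ lies in its negative part. Section~\ref{s5} combines the two steps, and Section~\ref{s6} contains boundedness and examples.

\begin{remark}
Our main external tool is Langer's inequality \cite{L03}. The use of small boundary coefficients to bound curves goes back to \cite{L03} and to Miyaoka \cite{M08}, and optimizing the coefficients of exceptional curves is in the spirit of \cite{BHH87}. The local terms in Lemma~\ref{light} are estimates for two known invariants. At klt points this is the normalized volume, whose link with Langer's numbers was proposed in \cite{dBS23,Li21}; there we borrow a log canonical threshold argument from \cite{LX20}. At the other points it is Wahl's volume of a pair \cite{W23}. The study of the total transforms $E_j$ in Section~\ref{s5} follows \cite{RU19,FRU23}.
\end{remark}

We do not determine the best asymptotic constant, which lies between $8$ and $9$. Our nearly extremal examples for small $\eps$ have $\chi=1$, and better bounds may hold for large $\chi$. We also do not address the optimal length of T-singularities on rational surfaces, asked for in \cite{FRU23}.

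\tableofcontents

\section{Preliminaries}\label{prel}

We work over $\C$. Divisors have rational coefficients, a \textit{boundary} has coefficients in $[0,1]$, and $e(\cdot)$ is the topological Euler number. A surface is $\eps$-lc if all its log discrepancies are at least $\eps$.

Let $Q$ be a log canonical surface singularity. Let $C_1,\dots,C_r$ be the exceptional curves of its minimal resolution $X$, and put $b_i=-C_i^2$. We denote the discrepancy of $C_i$ by $-\delta_i$, so $0\le\delta_i\le1$, and $\delta_i\le1-\eps$ if $Q$ is $\eps$-lc. We recall the classification \cite[Chapter 4]{KM98} and the multiplicity formulas \cite{Ar66,Br68,La77} in the form we need.

\begin{proposition}\label{classification}
Let $m$ be the multiplicity of $Q$. Then $K_X\cdot C_i\ge0$ for all $i$, and one of the following holds.
\begin{itemize}
\item[(i)] $Q$ is rational, $\sum C_i$ is a tree of $\P^1$'s with at most four ends, and $\sum(b_i-2)\le m-2$. If $Q$ is klt, then equality holds, and the tree is either a chain or has three ends, one of which is a $(-2)$-curve meeting the central curve.
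\item[(ii)] $Q$ has geometric genus $1$, and $\sum C_i$ is a smooth elliptic curve, a rational curve with one node, or a cycle of $\P^1$'s. All $\delta_i$ equal $1$, and $\sum K_X\cdot C_i\le m$.
\end{itemize}
\end{proposition}

In case (i), let $v_i$ be the number of neighbours of $C_i$, and let $n_i$ be the sum of their coefficients $\delta_k$. Adjunction gives
\begin{equation}\label{adj}
b_i\delta_i=b_i-2+n_i .
\end{equation}
Since all $b_i\ge2$, it follows that
\begin{equation}\label{half}
\delta_i\ge1-2/b_i,\qquad \delta_k\ge\delta_i/2\ \text{ whenever $C_k$ meets $C_i$}.
\end{equation}

For a component $C_i$ of a nodal curve $C$ on a smooth surface, we write $-\hat b_i$ for the self-intersection of its strict transform after blowing up all nodes of $C$.

\begin{definition}
A rational number $\mu\ge4$ is \textit{admissible} for $Q$ if $\delta_i\hat b_i\le\mu$ and $6\delta_i\le\mu$ for all $i$. It is admissible for $W$ if it is so for every singular point of $W$.
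\end{definition}

\begin{lemma}\label{admissible}
\begin{itemize}
\item[(i)] If $Q$ has multiplicity at most $m$, then all $b_i\le m+2$, and $m+4$ is admissible.
\item[(ii)] If $Q$ is $\eps$-lc with $\eps\le\frac13$ rational, then $\frac2\eps-2$ is admissible.
\item[(iii)] If $Q$ is $\eps$-lc, then its multiplicity is at most $2/\eps$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) For a tree or an irreducible curve we have $b_i\le m$ and $\hat b_i\le b_i+4$. For a cycle we have $b_i\le m+2$ and $\hat b_i=b_i+2$. Also $m+4\ge6$.

(ii) Put $a_i=1-\delta_i\ge\eps$. By \eqref{adj}, $b_ia_i=2-n_i$, and so $\delta_ib_i\le(2-n_i)(\frac1\eps-1)$. By \eqref{half}, $\delta_iv_i\le2n_i\le n_i(\frac1\eps-1)$. Adding these, $\delta_i\hat b_i\le\frac2\eps-2$. Finally $6\delta_i\le6(1-\eps)\le\frac2\eps-2$.

(iii) Summing $b_ia_i=2-n_i$ over the tree gives $\sum(b_i-2)a_i=2-\sum(2-v_i)a_i$. For a chain the last sum is $a_1+a_r\ge2\eps$. Otherwise it is the sum of the $a_i$ at the three ends minus the value $a$ at the central curve. One end has value $(1+a)/2\ge a$, so the sum is again at least $2\eps$. Hence $\sum(b_i-2)\le\frac2\eps-2$.
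\end{proof}

Let $B$ be a boundary on a normal surface $V$. Langer \cite[\S3]{L03} attaches a local analytic invariant $\eo(y;V,B)$ to each point $y\in V$. At a smooth point of $V$ it is $1$ outside $\Supp B$, and it is $1-\beta$ if $\Supp B$ is smooth there with coefficient $\beta$. The number $\eo(V,B)$ is the Euler number of $V$ with points counted with these weights.

\begin{theorem}[Langer]\label{langer}
Let $(V,B)$ be log canonical.
\begin{itemize}
\item[(i)] We have $\eo(y;V,B)\le1$ for all $y$.
\item[(ii)] If $f\colon(V',y')\to(V,y)$ is a finite map of germs and $K_{V'}+B'=f^*(K_V+B)$ with $B'$ a boundary, then $\eo(y';V',B')=\deg f\cdot\eo(y;V,B)$.
\item[(iii)] If $V$ is projective and $K_V+B$ is big, with negative part $N$ in its Zariski decomposition, then $(K_V+B)^2\le3\eo(V,B)+\frac14N^2$.
\end{itemize}
\end{theorem}

For (i) see \cite[(0.2.1)--(0.2.3)]{L03}. Part (ii) is \cite[7.1]{L03}, the local form of \cite[Corollary 3.7]{L03}. Part (iii) is \cite[Corollary 5.2]{L03}; see also \cite[\S2]{P11}.

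\begin{lemma}\label{zero}
If $(V,B)$ is log canonical and $y$ lies on a component of $B$ with coefficient $1$, then $\eo(y;V,B)\le0$.
\end{lemma}

\begin{proof}
The germ $(V,y)$ is klt, so it is a quotient singularity. By Theorem~\ref{langer}(ii) we may assume that it is smooth. A branch with coefficient $1$ is then smooth, say $\{v=0\}$ in coordinates $u,v$. Under $(u,v)\mapsto(u,v^n)$ the pair pulls back to a log canonical pair with a boundary. So $\eo(y;V,B)\le1/n$ for every $n$.
\end{proof}

\section{The set-up and first estimates}\label{s3}

Let $W$ be a normal projective surface with log canonical singularities and $K_W$ ample. Let $\phi\colon X\to W$ be the minimal resolution, with reduced exceptional divisor $C=\sum C_i$. We put
$$\Delta=\sum\delta_iC_i,\qquad L=\phi^*K_W=K_X+\Delta .$$
The divisor $L$ is nef and big, and $L\cdot C_i=0$ for all $i$. The number $\chi=\chi(\O_W)$ is $\chi(\O_X)$ plus the number of non-rational singular points. We fix $\mu$ admissible for $W$.

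We first record what the orbifold inequality gives directly. For a quotient singularity $Q=\C^2/G$ of length $r$, with $G$ acting freely outside the origin, put
$$c(Q)=\sum_{i=1}^r\delta_i(b_i-2)-r-1+\frac1{|G|}.$$
For $\frac1b(1,1)$ this equals $(b-1)(b-5)/b$.

\begin{proposition}\label{classical}
If $W$ is klt, then $K_W^2\le9\chi+\frac34\sum_Qc(Q)$. If $W$ is $\eps$-lc with $\eps>\frac13$, then $K_W^2\le9\chi$.
\end{proposition}

\begin{proof}
We have $K_W^2=K_X^2+\sum\delta_i(b_i-2)$ and $\eo(W)=e(X)-\sum_Q(r+1-1/|G|)$. Noether's formula gives $K_W^2+\eo(W)=12\chi+\sum c(Q)$, and $K_W^2\le3\eo(W)$ gives the first claim. If $\eps>\frac13$, then at each $Q$ we have $\delta_i<\frac23$ and $\sum(b_i-2)\le3$, by Lemma~\ref{admissible}(iii). Thus $c(Q)<0$ if $r\ge2$. If $r=1$, then $b\le5$ and $c(Q)\le0$.
\end{proof}

For a birational morphism $\pi\colon X\to Y$, a subscript $Y$ denotes push-forward.

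\begin{lemma}\label{mmp}
Let $0<\tau<1$ be rational. There is a birational morphism $\pi\colon X\to Y$ onto a smooth surface with the following properties.
\begin{itemize}
\item[(i)] If $K_X+\tau\Delta$ is pseudoeffective, then $P=\pi^*(K_Y+\tau\Delta_Y)$ is nef, and $K_X+\tau\Delta-P$ is effective and $\pi$-exceptional.
\item[(ii)] Otherwise $Y$ is $\P^2$ or a $\P^1$-bundle, and $(K_X+\tau\Delta)\cdot H<0$, where $H$ is the pull-back of a line or of a fibre respectively.
\end{itemize}
\end{lemma}

\begin{proof}
On each smooth $Y$ dominated by $X$ the divisor $L_Y$ is nef, and $K_Y+\tau\Delta_Y=(1-\tau)K_Y+\tau L_Y$. An extremal ray on which this is negative is therefore $K_Y$-negative. So the minimal model program for $K_X+\tau\Delta$ contracts only $(-1)$-curves, and it ends as stated.
\end{proof}

For a set of indices $I$ and $t\in\Q$, we put
$$\Theta=\sum_{i\in I}\delta_iC_i,\qquad d=\sum_{i\in I}\delta_i,\qquad Z_t=L-(1-t)\Theta .$$
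As $L\cdot\Theta=0$ and $-\Theta^2\le\sum_{i\in I}\delta_i^2b_i\le\mu d$, we have
\begin{equation}\label{basic}
K_W^2\le Z_t^2+(1-t)^2\mu d .
\end{equation}
Moreover, if a class $H$ satisfies $H\cdot C_i=0$ for all $i\notin I$, then
\begin{equation}\label{degree}
Z_t\cdot H=(K_X+t\Delta)\cdot H .
\end{equation}
Thus the curves outside $I$ will not have to be counted.

\begin{proposition}\label{nonpsef}
If $K_X+\frac1\mu\Delta$ is not pseudoeffective, then $\chi\ge1$ and $K_W^2\le\frac94(\mu-1)^2$.
\end{proposition}

\begin{proof}
Apply Lemma~\ref{mmp}(ii) with $\tau=1/\mu$. Let $I=\{i: H\cdot C_i>0\}$ and $h=\Delta\cdot H$. Then $d\le h$, and $L\cdot H>0$.

If $Y=\P^2$, then $3<h<3\mu$. By \eqref{degree} and the Hodge index theorem, $Z_t^2\le(th-3)^2$. For $t=(h+9)/(4h)$, inequality \eqref{basic} gives
$$K_W^2\le\frac{(h-3)^2}{16}+\frac{9\mu(h-3)^2}{16h}.$$
The right side increases with $h$, and equals $\frac94(\mu-1)^2$ at $h=3\mu$. Also $\chi\ge\chi(\O_X)=1$.

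If $Y$ is a $\P^1$-bundle, then $2<h<2\mu$. For $t=2/h$ we have $Z_t\cdot H=0$, so $Z_t^2\le0$. Hence $K_W^2\le\mu(h-2)^2/h\le2(\mu-1)^2$. Some $C_i$ dominates the base curve. So either the base is rational, or it is elliptic and $W$ has a non-rational point. In both cases $\chi\ge1$.
\end{proof}

\section{An inequality for boundaries with small coefficients}\label{s4}

In this section $X$ is any smooth projective surface.

\begin{theorem}\label{key}
Let $C=\sum C_i$ be a nodal curve on $X$, and let $g_i$ be the geometric genus of $C_i$. Let $A=\sum\alpha_iC_i$ with $0\le\alpha_i\le\frac14$. Suppose that $K_X+A$ is big, with Zariski decomposition $P+N$, and that $A$ and $N$ have no common component. Then
$$P^2\le9\chi(\O_X)+\sum_i\big(6\alpha_i(g_i-1)+3\alpha_i^2\hat b_i\big).$$
\end{theorem}

We will contract $N$ and apply Langer's inequality to the image of $4A$. The difficulty is that this pair need not be log canonical.

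First blow up the nodes of $C$. This adds an effective exceptional divisor to the pull-back of $K_X+A$, so it preserves the hypotheses and $P^2$. We may thus assume that the $C_i$ are smooth and disjoint, and $\hat b_i=-C_i^2$.

If $N\ne0$, then some component $E$ of $N$ has $(K_X+A)\cdot E=N\cdot E<0$. As $A\cdot E\ge0$ and $E^2<0$, it is a $(-1)$-curve with $A\cdot E<1$. We contract it and repeat. This gives a composition of blow-ups $\pi\colon X\to Y$ which contracts no component of $A$, with $Y$ smooth and $P=\pi^*(K_Y+A_Y)$.

Put $D=4A_Y$, which is a boundary. The points blown up by $\pi$, on $Y$ or infinitely near to it, will be called \textit{centers}. For a point $p$ on or infinitely near to $Y$, let $x_p$ be the multiplicity at $p$ of the strict transform of $D$. At a center we have $x_p<4$. At any other point this strict transform has smooth or empty support, and so $x_p\le1$.

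\begin{definition}
A \textit{model} is a pair $(V,B)$ as follows. The surface $V$ is obtained from $Y$ by blow-ups, with exceptional curves $F_k$, and $B$ is the strict transform of $D$ plus a boundary $\sum\beta_kF_k$.

Let $p$ be on or infinitely near to $V$. The \textit{weights} at $p$ are the $\beta_k$ such that the strict transform of $F_k$ contains $p$, together with
\begin{itemize}
\item the two numbers $x_p/2,\ x_p/2$, if $p$ is a center;
\item the single number $x_p$, if $p$ is not a center.
\end{itemize}
We write $s_p$ for their sum, which is the multiplicity of the strict transform of $B$, and $w_p$ for their second elementary symmetric function.
\end{definition}

Let $\lambda$ be the largest weight at $p$. The squares of the weights add up to at most $\lambda s_p$, and so
\begin{equation}\label{balanced}
w_p\ge s_p^2/4\qquad\text{if }\lambda\le s_p/2 .
\end{equation}
If $\lambda>s_p/2$, then $\lambda$ is not one of the two equal weights. It is therefore the coefficient of a curve which is smooth at $p$, and
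\begin{equation}\label{unbalanced}
w_p\ge\lambda(s_p-\lambda),\quad s_p-\lambda<\lambda\le1\qquad\text{if }\lambda>s_p/2 .
\end{equation}
In both cases $w_p\ge\max(0,s_p-1)$.

Only finitely many $w_p$ are non-zero. Writing $B=\sum c_jB_j$, and $B_j^\nu$ for the normalization of $B_j$, we define
$$\Psi(V,B)=3e(V)-3\sum_jc_j\,e(B_j^\nu)-(K_V+B)^2+3\sum_pw_p ,$$
where $p$ runs over the points on or infinitely near to $V$.

\begin{lemma}\label{heavy}
There is a model $(V,B)$ with $\Psi(V,B)\le\Psi(Y,D)$ and $s_y\le2$ for all $y\in V$.
\end{lemma}

\begin{proof}
Take a model with all multiplicities at most $4$, such as $(Y,D)$, and suppose that $s=s_y>2$ at some point $y$. Blow up $y$, and give the exceptional curve $F$ the coefficient $\beta=2-s/2\in[0,1)$. The multiplicities along $F$ are at most $s+\beta\le4$.

In $\Psi$ the term $w_y$ disappears. At each point $p$ of $F$ or of its strict transforms, $w_p$ grows by $\beta$ times the old value of $s_p$. These old values add up to the intersection number of $F$ with the strict transform of $B$, which is $s$. So $\Psi$ changes by
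$$3-6\beta+(s-1-\beta)^2+3\beta s-3w_y=\tfrac34s^2-3w_y .$$
Since $s>2$, case \eqref{unbalanced} cannot occur at $y$. By \eqref{balanced}, $\Psi$ does not increase.

We repeat this step. A point with $s_y>2$ is not a normal crossing point of the total transform of $\Supp D$, so the process stops by embedded resolution.
\end{proof}

\begin{lemma}\label{light}
If $(V,B)$ is a model with $s_y\le2$ for all $y\in V$, then $\Psi(V,B)\ge0$.
\end{lemma}

\begin{proof}
Let $\Sigma$ be the set of singular points of $\Supp B$. For $y\in\Sigma$, let $\rho_y\le s_y$ be the number of branches of $B$ at $y$, counted with their coefficients.

We construct a projective birational morphism $g\colon V'\to V$ which is an isomorphism outside $\Sigma$. Let $B'$ be the strict transform of $B$ plus the reduced exceptional divisor, and write
$$K_{V'}+B'=g^*(K_V+B)+\sum_{y\in\Sigma}\Gamma_y,$$
with $\Gamma_y$ supported over $y$. We will arrange that $(V',B')$ is log canonical, that $g^{-1}(\Sigma)\subset\lfloor B'\rfloor$, and that
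\begin{align}
\Gamma_y\ge0,\quad \rho_y-1-\tfrac14\Gamma_y^2&\le w_y &&\text{if $(V,B)$ is klt at $y$,}\label{kltcost}\\
\rho_y-1-\tfrac13\Gamma_y^2&\le\textstyle\sum_{p\ge y}w_p&&\text{otherwise.}\label{nonkltcost}
\end{align}
Here $p\ge y$ means that $p$ is $y$ or is infinitely near to $y$.

\medskip
\textbf{(Case 1):} $(V,B)$ is klt at $y$. Write $\ld$ for log discrepancies with respect to $(V,B)$. Take local parameters $u,v$ and positive integers $k,l$, to be chosen below. Let $\nu$ be the monomial valuation with $\nu(u)=k$ and $\nu(v)=l$. The ideal $\mathfrak a=(u^l,v^k)$ has multiplicity $kl$. Its log canonical threshold $c$ with respect to $(V,B)$ at $y$ satisfies $0<c\le\ld(\nu)/(kl)$.

Let $G$ be a divisor over $y$ that computes $c$, and put $o=\ord_G\mathfrak a$, so that $\ld(G)=co$. Over $y$, let $g$ extract only $G$. Then $\Gamma_y=co\,G\ge0$.

Take a resolution $f\colon Z\to V'$ with $\mathfrak a\O_Z=\O_Z(-M)$. Every element of $\mathfrak a$ vanishes to order at least $o$ along $G$, so $M-of^*G$ is effective and $f$-exceptional. This has two consequences. First, $(V',B')$ is log canonical over $y$, because $(V,B,\mathfrak a^c)$ is log canonical. Second, $kl=-M^2\ge-o^2G^2$. Therefore
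$$-\Gamma_y^2\le c^2kl\le\ld(\nu)^2/(kl).$$

Put $s=s_y$, and let $\lambda$ be the largest weight at $y$. If $\lambda\le s/2$, take $k=l=1$. Then $\ld(\nu)=2-s$, and by \eqref{balanced}
$$\rho_y-1-\tfrac14\Gamma_y^2\le s-1+\tfrac14(2-s)^2=\tfrac14s^2\le w_y .$$
If $\lambda>s/2$, let $\{v=0\}$ be the curve with coefficient $\lambda$. We have $\lambda<1$ as the pair is klt. Choose $k,l$ with $k(1-s+\lambda)=l(1-\lambda)$. Then $l>k$, so $\nu(B)\ge\lambda l+(s-\lambda)k$, and $\ld(\nu)\le2l(1-\lambda)$. By \eqref{unbalanced},
$$\rho_y-1-\tfrac14\Gamma_y^2\le s-1+(1-\lambda)(1-s+\lambda)=\lambda(s-\lambda)\le w_y .$$

\medskip
\textbf{(Case 2):} $(V,B)$ is not klt at $y$. Blow up $y$ and finitely many points $p$ over it to get a log resolution $f\colon Z\to V$ near $y$. Let $R$ be its reduced exceptional divisor and $\tilde B$ the strict transform of $B$. Over $y$, let $V'$ be the relative minimal model of $(Z,\tilde B+R)$. Then $(V',B')$ is dlt there. If $g^{-1}(y)$ is a curve, it lies in $\lfloor B'\rfloor$. If it is a point, it is a non-klt point of a dlt pair, so again it lies in $\lfloor B'\rfloor$.

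For each blown-up point $p$, let $E_p$ be the total transform of its exceptional curve. Let $n_p$ be the number of exceptional curves over $y$ that contain $p$. Thus $n_y=0$, and $n_p\in\{1,2\}$ for $p\ne y$. Then $R=\sum(1-n_p)E_p$, and so
$$\rho_y=\tilde B\cdot R=s_y-\sum_{n_p=2}s_p,$$
$$\Gamma^0:=K_Z+\tilde B+R-f^*(K_V+B)=\sum(2-n_p-s_p)E_p .$$
Put $\Gamma^1=-\sum(s_p+n_p-2)_+E_p$, where $a_+=\max(a,0)$. Then $\Gamma^1\le\Gamma^0$.

The pull-back of $\Gamma_y$ to $Z$ is $f$-nef, and it differs from $\Gamma^0$ by curves contracted on $V'$. Hence $\Gamma_y\cdot\Gamma^1\le\Gamma_y\cdot\Gamma^0=\Gamma_y^2$. Together with $(\Gamma^1-\Gamma_y)^2\le0$, this gives $-\Gamma_y^2\le-(\Gamma^1)^2$. Since $s_p\le s_y\le2$, we obtain
$$\rho_y-1-\tfrac13\Gamma_y^2\le(s_y-1)+\tfrac13\sum_{n_p=1}(s_p-1)_+^2+\sum_{n_p=2}\big(\tfrac13s_p^2-s_p\big).$$
The last sum is at most $0$. Moreover $s_y-1\le w_y$ and $(s_p-1)_+^2\le(s_p-1)_+\le w_p$. This proves \eqref{nonkltcost}.

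\medskip
We now apply Theorem~\ref{langer}(iii) to $(V',B')$. On a common resolution of $X$ and $V'$, the canonical divisor plus the strict transform of $A$ is at least the pull-back of $K_X+A$, because $A$ has multiplicity less than $1$ everywhere on $X$. So that divisor is big. Its push-forward to $V'$ is at most $K_{V'}+B'$, which is therefore big.

Let $\Gamma^+$ be the sum of the $\Gamma_y$ from Case 1. Then $K_{V'}+B'-\Gamma^+$ is pulled back from the surface on which $\Gamma^+$ is contracted. So the negative part of $K_{V'}+B'$ is $\Gamma^+$ plus the pull-back of a negative part, and its square is at most $(\Gamma^+)^2$. Thus
$$3\eo(V',B')\ge(K_V+B)^2+\tfrac34\sum_{\text{Case 1}}\Gamma_y^2+\sum_{\text{Case 2}}\Gamma_y^2 .$$
All but finitely many points over $\Sigma$ have local Euler number $0$, and by Lemma~\ref{zero} the others contribute at most $0$. Counting the points of $V\setminus\Sigma$ gives
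$$\eo(V',B')\le e(V)-\sum_jc_j\,e(B_j^\nu)+\sum_{y\in\Sigma}(\rho_y-1).$$
These two inequalities, with \eqref{kltcost} and \eqref{nonkltcost}, show that $\Psi(V,B)\ge0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{key}]
The two lemmas give $\Psi(Y,D)\ge0$. For this model, $w_p=x_p^2/4$ at the centers and $w_p=0$ elsewhere. Summing over the centers, $\sum x_p^2=16(A_Y^2-A^2)$. Using $e(Y)=12\chi(\O_X)-K_Y^2$, we find
\begin{align*}
\Psi(Y,D)&=3e(Y)+24\sum\alpha_i(g_i-1)-(K_Y+4A_Y)^2+12(A_Y^2-A^2)\\
&=36\chi(\O_X)+24\sum\alpha_i(g_i-1)+12\sum\alpha_i^2\hat b_i-4P^2. \qedhere
\end{align*}
\end{proof}

\begin{example}
Theorem~\ref{key} is sharp. The $48$ lines on the Fermat quartic meet in $192$ double points and $24$ quadruple points, and their sum is nef with square $576$. Blowing up these points gives $48$ disjoint $(-12)$-curves. For $\alpha_i=\frac18$, both sides of the inequality equal $9$.
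\end{example}

\section{Effective bounds for volumes and lengths}\label{s5}

We return to the notation of Section~\ref{s3}.

\begin{proposition}\label{count}
Suppose that $K_X+\frac1\mu\Delta$ is pseudoeffective. Put $\tau=\frac3{2\mu}$, and take $\pi$ and $P$ as in Lemma~\ref{mmp}(i). Let $I$ index the curves $C_i$ not contracted by $\pi$. Then
$$0<P^2\le9\chi-\frac{9d}{4\mu}.$$
In particular $\chi\ge1$ and $d<4\mu\chi$.
\end{proposition}

\begin{proof}
The divisor $K_X+\tau\Delta$ is a positive combination of $K_X+\frac1\mu\Delta$ and $L$. So it is big, and $P^2>0$. Write $K_X+\tau\Delta=P+N_0$, and subtract from both $\tau\Delta$ and $N_0$ their coefficientwise minimum. We get a Zariski decomposition $K_X+A=P+N$ in which $A=\sum\alpha_iC_i$ and $N$ have no common component. Here $0\le\alpha_i\le\tau\delta_i\le\frac14$, and $\alpha_i=\tau\delta_i$ for $i\in I$.

As $\alpha_i\hat b_i\le\tau\mu=\frac32$, the $i$-th term in Theorem~\ref{key} is at most $\alpha_i(6g_i-\frac32)$. Hence
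$$P^2\le9\chi(\O_X)+\tfrac32\sum g_i-\tfrac32\tau d .$$
Finally, $\chi(\O_X)+\sum g_i\le\chi$.
\end{proof}

(The inequality $\chi\ge1$ is due to Blache \cite{Bl94}.)

\begin{theorem}\label{maintheorem}
If $\mu$ is admissible for $W$, then
$$K_W^2\le\tfrac94(\mu-1)^2\chi .$$
If $K_X$ is pseudoeffective, then $K_W^2\le\mu^2\chi$.
\end{theorem}

\begin{proof}
By Proposition~\ref{nonpsef} we may assume that we are in the situation of Proposition~\ref{count}. Take $0\le\sigma<\tau\le t$ with $K_X+\sigma\Delta$ pseudoeffective. Intersecting this divisor with $P$ gives $(\tau-\sigma)\Delta\cdot P\le P^2$. By \eqref{degree},
$$0<Z_t\cdot P=P^2+(t-\tau)\Delta\cdot P\le\frac{t-\sigma}{\tau-\sigma}P^2 .$$
The Hodge index theorem gives $Z_t^2\le(Z_t\cdot P)^2/P^2$. So \eqref{basic} and Proposition~\ref{count} yield
$$K_W^2\le\Big(\frac{t-\sigma}{\tau-\sigma}\Big)^2\Big(9\chi-\frac{9d}{4\mu}\Big)+(1-t)^2\mu d .$$
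Take $\sigma=\frac1\mu$ and $t=\frac{\mu+3}{4\mu}$. Then $\frac{t-\sigma}{\tau-\sigma}=\frac{\mu-1}2$ and $1-t=\frac{3(\mu-1)}{4\mu}$. The terms in $d$ cancel, leaving $\frac94(\mu-1)^2\chi$. If $K_X$ is pseudoeffective, take $\sigma=0$ and $t=\frac12$. The terms in $d$ cancel again, leaving $\mu^2\chi$.
\end{proof}

\begin{corollary}\label{epsbound}
Let $W$ be $\eps$-lc. If $\eps>\frac13$, then $K_W^2\le9\chi$. If $\eps\le\frac13$, then $K_W^2\le9(\frac1\eps-\frac32)^2\chi$, and $K_W^2\le4(\frac1\eps-1)^2\chi$ when $W$ is not rational. In all cases $K_W^2\le9\chi/\eps^2$.
\end{corollary}

\begin{proof}
The first case is Proposition~\ref{classical}. In the second, we may assume by continuity that $\eps$ is rational, and take $\mu=\frac2\eps-2$ by Lemma~\ref{admissible}. The surface $X$ is not ruled over an irrational curve, since then all $C_i$ would be vertical and $L$ would be negative on fibres. So $K_X$ is pseudoeffective unless $W$ is rational.
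\end{proof}

We turn to lengths. Suppose that all points of $W$ have multiplicity at most $m\ge2$, and put $\mu=m+4$. Take $\pi\colon X\to Y$ and $I$ from Proposition~\ref{count} if it applies, and from the proof of Proposition~\ref{nonpsef} otherwise. In both cases $\chi\ge1$ and $d\le4\mu\chi$. Each $C_i$ with $i\notin I$ is contracted by $\pi$, or maps onto a fibre of the $\P^1$-bundle $Y$.

Put $\Delta'=\Delta-\Theta$, and let $E_j$ be the total transforms on $X$ of the exceptional curves of the blow-ups in $\pi$. The push-forward of $Z_0=K_X+\Delta'$ is $K_Y$, plus a non-negative multiple of a fibre in the bundle case. Its square is at most $K_Y^2\le9\max(1,\chi(\O_Y))\le9\chi$. On the other hand $Z_0^2\ge-\mu d$ by \eqref{basic}. Since $Z_0^2=(\pi_*Z_0)^2-\sum(Z_0\cdot E_j)^2$, we get
\begin{equation}\label{energy}
\sum_j(1-\Delta'\cdot E_j)^2\le9\chi+\mu d .
\end{equation}

\begin{lemma}\label{string}
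Let $R_1,\dots,R_n$ be a chain of $(-2)$-curves in $C$, all contracted by $\pi$. The $n$ blow-ups that create them contribute at least $n-\mu$ to the left side of \eqref{energy}.
\end{lemma}

\begin{proof}
We may assume $n>\mu$. The $(-2)$-curve created by the $j$-th blow-up has class $E_j-E_{j'}$ for some $j'$. In view of the intersection numbers in the chain, we can renumber the $E_j$, and reverse the chain if necessary, so that $R_k=E_k-E_{k+1}$.

Let $G$ be a component of $\Delta'$ outside the chain. We have $G\cdot R_k\ge0$, and the only curve negative on $E_n$ is $R_n$. So $G\cdot E_1\ge\dots\ge G\cdot E_n\ge0$. Since $(\pi_*G)^2=0$, Lemma~\ref{admissible}(i) gives $\sum_j(G\cdot E_j)^2=-G^2\le m+2$. Thus $G\cdot E_k=0$ for $m+3\le k\le n$.

For these $k$ it follows that $\Delta'\cdot E_k=\delta(R_{k-1})-\delta(R_k)$, where $\delta(\cdot)$ is the coefficient in $\Delta$. These numbers add up to at most $1$. Using $(1-a)^2\ge1-2a$, the contribution is at least $(n-m-2)-2$.
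\end{proof}

\begin{theorem}\label{length}
If all points of $W$ have multiplicity at most $m\ge2$, then $K_W^2\le\frac94(m+3)^2\chi$, and each non-ADE singularity $Q\in W$ has length $r\le125(m+4)^2\chi$.
\end{theorem}

\begin{proof}
The first claim is Theorem~\ref{maintheorem} with $\mu=m+4$.

Call a curve over $Q$ \textit{special} if it is $K_X$-positive or has at least three neighbours. By Proposition~\ref{classification} there are between $1$ and $m$ special curves. The other curves form at most $m+3$ chains of $(-2)$-curves, each attached at an end to a special curve.

We claim that special curves have $\delta_i\ge\frac13$. This is clear if $Q$ is not rational, and it follows from \eqref{half} if $b_i\ge3$. Let $C_i$ be a $(-2)$-curve with at least three neighbours, and take a path from it to a nearest curve with $b_k\ge3$. By \eqref{adj} and \eqref{half}, every neighbour of $C_i$ has coefficient at most $\delta_i$. By \eqref{adj} the coefficients along the path form a concave sequence, so they never increase. Thus $\delta_i\ge\delta_k\ge\frac13$.

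Along each of our chains the coefficients are in arithmetic progression. The progression extends one step in both directions, with a term at least $\frac13$ on one side and at least $0$ on the other. So each chain has a subchain of at least half its length on which $\delta_i\ge\frac16$. If $r'$ is the total length of these subchains, then $r\le m+2r'$.

At most $6d$ of these $r'$ curves have their index in $I$. Removing them leaves at most $m+3+6d$ chains in $\Supp\Delta'$. Each contains at most one curve not contracted by $\pi$, since distinct fibres are disjoint. By Lemma~\ref{string}, such a chain of length $n$ contributes at least $n-1-2\mu$ to \eqref{energy}. Different chains involve different blow-ups, and so
$$r'\le6d+(m+3+6d)(2\mu+1)+9\chi+\mu d\le(54\mu^2+49\mu+9)\chi .$$
As $\mu\ge6$, we conclude that $r\le(108\mu^2+99\mu+18)\chi\le125\mu^2\chi$.
\end{proof}

\section{Applications and examples}\label{s6}

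We first deduce boundedness. We then test the constants and the hypotheses on examples.

\begin{corollary}\label{bounded}
For fixed $m$ and $\chi$, the normal stable surfaces $W$ with $\chi(\O_W)=\chi$ and all multiplicities at most $m$ form a bounded family. The same holds for the $\eps$-lc stable surfaces with fixed $\eps$ and $\chi$.
\end{corollary}

\begin{proof}
By Theorem~\ref{length} and Lemma~\ref{admissible}(i), the non-ADE singularities have finitely many weighted dual graphs. So the $\delta_i$ have bounded denominators, and so does $K_W^2=K_X^2+K_X\cdot\Delta$. As $K_W^2$ is bounded, it takes finitely many values. Stable surfaces of a given volume are bounded by \cite{A94}. The last assertion follows from Lemma~\ref{admissible}(iii).
\end{proof}

\begin{corollary}
For each $\eps>0$, the $\eps$-lc surfaces with ample canonical class and $p_g=0$ form a bounded family, and they satisfy $K^2\le9/\eps^2$. In particular, klt rational surfaces with ample canonical class and all local Cartier indices at most $n$ are bounded, with $K^2\le9n^2$.
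\end{corollary}

\begin{proof}
We have $1\le\chi\le1+p_g$, and a klt point of index at most $n$ is $\frac1n$-lc.
\end{proof}

\begin{example}\label{lines}
Consider $n$ lines in $\P^2$ with $t$ multiple points. Assume that each line contains exactly $m+1\ge5$ of these points, and that each point $p$ lies on $k_p$ lines with $3\le k_p\le n/3$. Let $X$ be the blow-up of all multiple points. The lines become disjoint $(-m)$-curves. Contracting their sum $C$ gives a rational surface $W$ with $n$ points $\frac1m(1,1)$, which is $\frac2m$-lc. We have
$$L\equiv\Big(1-\frac2m-\frac3n\Big)C+\sum_p\Big(1-\frac{3k_p}n\Big)E_p,\qquad K_W^2=9-t+\frac{n(m-2)^2}m .$$
The Fermat, Klein and Wiman arrangements (see \cite{BHH87}) give the following values.
\begin{center}
\begin{tabular}{|l|c|c|c|c|c|}
\hline
Arrangement & $n$ & $t$ & $m$ & $K_W^2$ & Bound in Theorem~\ref{A}\\ \hline
Fermat, $m\ge6$ & $3m$ & $m^2+3$ & $m$ & $2(m-3)^2$ & $9(m-3)^2/4$\\ \hline
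Klein & $21$ & $49$ & $7$ & $35$ & $36$\\ \hline
Wiman & $45$ & $201$ & $15$ & $315$ & $324$\\ \hline
\end{tabular}
\end{center}

Let us check that $K_W$ is ample. We have $L\cdot E_p=k_p(1-\frac2m)-1>0$. Any other curve outside $C$ of non-positive $L$-degree must miss $C$ and every $E_p$ with $k_p<n/3$. This is impossible in the last two cases, where all $k_p<n/3$. In the Fermat case, its image in $\P^2$ would have multiplicity equal to its degree at three non-collinear points, which is also impossible.

For $m=6$ we get a $\frac13$-lc surface with $K_W^2=18\chi$. Hence the range $\eps>\frac13$ for the inequality $K_W^2\le9\chi$ is optimal.
\end{example}

\begin{example}
Theorem~\ref{A} fails in every positive characteristic. Apply the same construction to all $q^2+q+1$ lines defined over $\mathbb F_q$, with $q\ge4$. The result is a $\frac2q$-lc rational surface with ample canonical class and
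$$K_W^2=9+(q^2+q+1)(q-1)(q-4)/q,$$
which grows like $q^3$.
\end{example}

\begin{example}
Outside the klt case, the multiplicity in Theorem~\ref{B} cannot be replaced by the Cartier index. Take a nodal plane curve of degree $n\ge7$ and geometric genus $1$, and blow up its $n(n-3)/2$ nodes. Its strict transform $C$ satisfies
$$K_X+C\equiv\Big(1-\frac3n\Big)C+\Big(1-\frac6n\Big)\sum E_p .$$
This divisor is nef and big, and $C$ is the only curve on which it has degree zero. Contracting $C$ gives a normal Gorenstein stable surface with $\chi=2$ and $K^2=(n-3)(n-6)/2$.

Normality cannot be dropped either, since non-normal stable surfaces can have $\chi<0$ \cite{LR16}.
\end{example}

\end{document}
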